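\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[hidelinks]{hyperref}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ceil}[1]{\lceil #1\rceil}
\newcommand{\floor}[1]{\lfloor #1\rfloor}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\title{Tight Bounds for Load Balancing with Dynamic Balls and Bins}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the placement of $n$ balls in $m$ bins when balls and bins both come and go. For a user-specified $\eps\in[0,1]$, no bin may hold more than $C=\ceil{(1+\eps)n/m}$ balls. As in consistent hashing, the placement must be history independent, that is, determined by the current balls, the current bins, and the hash functions. We determine how many balls such a scheme has to move. Let
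\[
\lambda=1+\frac{\log\min\{1/\eps,m\}}{\log(C+1)}.
\]

We present a scheme that moves $O(\lambda)$ balls in expectation when a ball is inserted or deleted, and $O(C\lambda)$ balls when a bin is inserted or deleted. A ball in the system is found by visiting $O(1)$ bins in expectation. The bounds hold for all $n$, $m$ and $\eps$. For comparison, the scheme of Aamand, Knudsen, and Thorup moves $O(1/\eps)$ balls per ball update when $C=O(1)$, and reaches $O(1)$ only when $C=\Omega(1/\eps^2)$. We reach $O(1)$ as soon as $C\ge(1/\eps)^{\Omega(1)}$.

We also prove matching lower bounds of $\Omega(\lambda)$ and $\Omega(C\lambda)$ for every history-independent scheme. The case $C=1$ gives a lower bound of $\Omega(\log 1/\eps)$ for strongly history-independent hash tables, where only a near-logarithmic bound was known.
\end{abstract}

\section{Introduction}\label{sec:intro}

A distributed service must assign its clients (\emph{balls}) to its servers (\emph{bins}), and maintain the assignment while clients and servers arrive and leave. No bin should be overloaded, an update should move few balls, and the bin of a ball should be easy to find from its ID. Consistent hashing~\cite{KLL97} and rendezvous hashing~\cite{TR98} meet the last two demands, but their loads are as uneven as those of a random assignment. Both are \emph{history independent}: once the hash functions are chosen, the placement depends only on the current sets of balls and bins. Parties who agree on these sets therefore agree on the placement, whatever order they saw the updates in.

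Mirrokni, Thorup, and Zadimoghaddam~\cite{MTZ18} added a hard bound on the loads while keeping history independence. With $n$ balls, $m$ bins, and a parameter $\eps$, no bin in their scheme holds more than
\[
C=\ceil{(1+\eps)n/m}
\]
balls. In expectation they move $O(1/\eps^2)$ balls per ball update and $O(C/\eps^2)$ per bin update. Aamand, Knudsen, and Thorup~\cite{AKT21} improved these bounds to $O(1/f)$ and $O(C/f)$, where
\[
f=\begin{cases}
\eps C & \text{if } C\le\log 1/\eps,\\
\eps\sqrt{C\log(1/(\eps\sqrt C))} & \text{if } \log 1/\eps\le C<1/(2\eps^2),\\
1 & \text{if } C\ge 1/(2\eps^2).
\end{cases}
\]
Their searches visit $O(1+\log(1/\eps)/C)$ bins, and their analysis assumes $1/\eps=n^{o(1)}$. They also show that $\Theta(1/f)$ is the number of random bins needed to find a non-full one, after each ball has been put in a random non-full bin. This is a natural benchmark, but it is not a lower bound on the number of moves.

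In this paper we find the optimal number of moves. Define
\begin{equation}\label{eq:lambda}
L=\log\min\{1/\eps,m\}\qquad\text{and}\qquad\lambda=1+\frac{L}{\log(C+1)}.
\end{equation}
We show that $\Theta(\lambda)$ moves per ball update and $\Theta(C\lambda)$ moves per bin update are necessary and sufficient.

\subsection{Background: History-Independent Allocation}

The closest work outside consistent hashing keeps the set of bins fixed.

\paragraph{Bins of Capacity One.}
For $C=1$ the problem is that of placing keys in a strongly history-independent hash table~\cite{BG07}. The random-permutation algorithm of Berger, Kuszmaul, Polak, Tidor, and Wein~\cite{BKPTW22} moves $O(1+\log 1/\eps)$ keys per update in expectation. Kuszmaul~\cite{Kus23} proved a lower bound of $\widetilde\Omega(\log 1/\eps)$, which matches up to lower-order factors. Splitting each bin into $C$ slots carries the upper bound over to larger capacities, but gains nothing from them. History-independent placements also appear in the recent worst-case open-addressing tables of Krapivin and Kuszmaul~\cite{KK26}.

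\paragraph{Large Capacities.}
Bender, Kuszmaul, Shi, and Silver~\cite{BKSS26} gave a history-independent scheme with maximum load $n/m+O(1)$ with high probability, and $O(\log\log(n/m))$ expected moves per ball update. Their scheme has the additional property that every ball is in one of two random bins.

\subsection{Our Scheme: Levels of Rapidly Shrinking Size}\label{sec:scheme}

The scheme rests on the following observation. Suppose that many balls probe a group of $g$ bins of capacity $C$ at random. These bins fill almost simultaneously: when a typical one becomes full, only $O(g\sqrt C)$ free places remain in the others. A ball evicted at that moment competes for these places with all unplaced balls. If $\Omega(g\sqrt C)$ balls will be left over in any case, we expect it to cause only $O(1)$ further evictions in the group. We therefore fill the bins in groups, or \emph{levels}, whose sizes shrink by a factor of about $\sqrt C$. We stop when about $\eps m$ bins remain. This gives $O(\lambda)$ levels, with $O(1)$ moves in each.

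Geometrically shrinking levels are familiar from multilevel, filter, and funnel hashing~\cite{BK90,FPSS05,FKK24}. History independence through greedy matching with fixed priorities is from~\cite{BG07}. We also borrow the even spreading of capacities from~\cite{MTZ18}, random resizing thresholds from~\cite{HHMPR05}, and padding with dummy balls as in~\cite{BKSS26}.

\paragraph{Parameters.}
The total capacity is $Q=\max\{m,\ceil{(1+\eps)n}\}$. We write $\mu=Q/m\ge1$, so $C=\ceil\mu$ for $n\geq 1$. Fix a uniformly random $\theta\in[0,1)$. For $y\ge1$, let $\hat y$ be the largest number of the form $2^{\theta+i}$, $i\in\mathbb Z$, that is at most $y$. Then $y/2<\hat y\le y$, and $y$ and $y'$ are rounded differently with probability at most $|\log_2(y/y')|$. The following parameters depend only on $\eps$, $\hat Q$ and $\hat m$:
\begin{gather*}
\kappa=\hat Q/\hat m,\qquad s=\floor{\eps\hat Q/2},\qquad a=\ceil{32(1+\eps\hat m)},\qquad k=2+\floor{\sqrt\kappa},\\
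a_j=ak^j,\qquad D=\min\{j\ge0: a_j\ge2\hat m\},\qquad w_j=2\min\{a_j,\ceil{2\hat m}\},\\
\Lambda=\ln(2+\hat m/a),\qquad T_j=100(1+\Lambda/\kappa)/a_{j-1}.
\end{gather*}
We have $Q-n\ge\eps Q/(1+\eps)\ge s$. We add the first $Q-s-n$ balls from a fixed list of dummy balls, so that there are exactly $Q-s$ balls in total.

\paragraph{The Bins.}
The bins are ranked $1,\dots,m$ by a random hash value. The bin of rank $i$ gets capacity $\ceil{(Q-i+1)/m}$, which is $\floor\mu$ or $\ceil\mu$. These capacities sum to $Q$. Level $0$ consists of the bins of rank at most $a_0$. For $1\le j\le D$, level $j$ consists of those with rank in $(a_{j-1},a_j]$.

Level $j$ has a table of $w_j$ \emph{positions}. In order of rank, each bin of the level takes the first vacant position in its own sequence of independent random positions of that table. The tables are at most half full, since $m<2\hat m$.

\paragraph{The Balls.}
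The placement is the outcome of a simulated process. It runs through phases $D,D-1,\dots,1$ and then a \emph{final phase}. Phase $j$ lasts for time $T_j$, and only the positions of level $j$ are \emph{open} in it. The final phase lasts forever, and all positions are open in it. Each ball \emph{proposes} to each open position according to an independent Poisson process of rate one. A proposal is accepted if the ball is still unplaced and the position holds a bin that is not full. The ball is then placed in that bin.

Every ball is eventually placed, and no load exceeds $C$. In a given phase, the proposals of a ball go to uniformly random open positions, with exponential waiting times between them. They can thus be generated one at a time by hashing the ball's ID, the phase, and a counter. In particular, the placement is history independent.

\subsection{Main Results}

A ball is \emph{moved} by an update if its bin is different before and after. An inserted or deleted ball counts as moved.

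\subsubsection{Fewer Moves for All Capacities}

\begin{theorem}\label{thm:upper}
Let $\eps\in[0,1]$. For all $n,m\ge1$, the scheme of Section~\ref{sec:scheme} keeps every load at most $C=\ceil{(1+\eps)n/m}$. With $L$ and $\lambda$ as in~\eqref{eq:lambda}, the following hold in expectation, with absolute constants.
\begin{enumerate}
\item[(i)] Inserting or deleting a ball moves $O(\lambda)$ balls.
\item[(ii)] Inserting or deleting a bin moves $O(C\lambda)$ balls.
\item[(iii)] A search visits $O(1)$ bins if the ball is present, and $O(1+L/C)$ bins if it is absent.
\end{enumerate}
\end{theorem}

Each bound is at least as good as the corresponding one in the main theorem of~\cite{AKT21}. Indeed, $\lambda\le3$ if $C\ge\eps^{-1/2}$, and otherwise $1/f=\Omega(\eps^{-1/2})$. For $C=O(1)$, the number of moves drops from $1/\eps$ to $\log 1/\eps$. For $C=1/\eps$, it drops from about $\eps^{-1/2}$ to a constant. The theorem includes the dynamically changing capacities, and it allows $\eps=0$, where the maximum load is $\ceil{n/m}$.

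If $\eps=1/d$ and $\sqrt d\le n/m\le d$, we get maximum load at most $\ceil{n/m}+1$ with $O(1)$ moves per ball update. This removes the factor $\log\log(n/m)$ of~\cite{BKSS26} and allows the bins to change. However, we do not confine a ball to two bins, so their result is not superseded in the two-choice model.

\subsubsection{Matching Lower Bounds}

The lower bound applies to any distribution over functions that map a set of balls and a set of bins to a placement. It needs no assumption about how searches are performed.

\begin{theorem}\label{thm:lower}
Let $n,m,C$ be positive integers with $C=(1+\eps)n/m$ and $\eps\in[0,1]$. Suppose that there are at least $3n$ ball IDs and $3m$ bin IDs. Consider a history-independent scheme that keeps every load at most $C$ whenever there are $n$ balls and $m$ bins. Then
\begin{enumerate}
\item[(i)] some insertion of a ball into a system with $n-1$ balls and $m$ bins moves $\Omega(\lambda)$ balls in expectation, and
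\item[(ii)] some insertion of a bin into a system with $n$ balls and $m$ bins moves $\Omega(C\lambda)$ balls in expectation.
\end{enumerate}
\end{theorem}

For $C=1$ and $\eps\ge1/m$, part (i) gives $\Omega(\log1/\eps)$. This closes the gap between~\cite{BKPTW22} and~\cite{Kus23}.

\subsection{The Model and its Limitations}

Hash functions are fully random, and updates and searches are chosen independently of them. A searcher knows $\hat Q$, $\hat m$, and the position tables, which have $O(m)$ entries in total. A bin knows its capacity and its balls, including dummies. It stores no pointers to balls placed elsewhere.

Our bounds are on expectations. With small probability an update changes $\hat Q$ or $\hat m$, and it may then move all balls. We count moves and the bins visited by searches. We do not optimize the time for computing which balls to move, which can always be done by comparing the two placements. Unlike~\cite{AKT21}, we do not treat practical hash families. Finally, we do not claim that the bound for absent balls is optimal when $C=o(L)$.

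\subsection{Roadmap of the Paper}

Section~\ref{sec:lemmas} describes how a level fills. Section~\ref{sec:unit} bounds the number of moves caused by one extra ball or one lost unit of capacity. Section~\ref{sec:updates} breaks all updates into such steps and proves parts (i) and (ii) of Theorem~\ref{thm:upper}. Part (iii) is proved in Section~\ref{sec:search}. Section~\ref{sec:lower} proves Theorem~\ref{thm:lower} and can be read on its own.

\section{Some Helpful Lemmas}\label{sec:lemmas}

Fix $n$, $m$ and $\theta$, and thereby all the parameters. We have $\mu/2<\kappa<2\mu$ and $s\le\eps Q/2\le\eps\hat m\mu\le4(s+1)$. Hence
\begin{equation}\label{eq:a}
32(\mu+s)\le a\mu=O(\mu+s),\qquad a=O(m),\qquad k=\Theta(\sqrt\mu).
\end{equation}
Moreover, $2\hat m/a\le\min\{1/\eps,m\}$, and $a_{D-1}<2\hat m$ if $D\ge1$. Hence
\begin{equation}\label{eq:D}
D=O(\lambda),\qquad\Lambda=O(1+L),\qquad w_{D-p}\le8m2^{-p}\quad(0\le p\le D).
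\end{equation}

\subsection{Regular Configurations}

We will pass through intermediate states that the scheme itself never produces. A \emph{configuration} consists of a finite set $X$ of balls and a finite set of \emph{sites}. Each site $b$ has a level in $\{0,\dots,D\}$ and an integer capacity $c_b\ge0$. It is \emph{in use} if $c_b>0$. The \emph{slack} is $\sum_bc_b-|X|$. The balls are placed by the process of Section~\ref{sec:scheme}, with sites in the role of positions. In the actual system, the sites are the positions, and vacant positions have capacity zero.

\begin{definition}
A configuration is \emph{regular} if the following hold.
\begin{enumerate}
\item[(R1)] At most $m+2$ sites are in use, and for each $j$, at most $a_j+2$ of them have level at most $j$.
\item[(R2)] All capacities are at most $4\mu$. All but at most one of the sites in use have $|c_b-\mu|\le3+\mu/m$.
\item[(R3)] If a level $j\ge1$ has a site in use, then the levels below $j$ have total capacity at least $a_{j-1}\mu/8$.
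\item[(R4)] The slack is between $s-1$ and $s+2\mu$.
\end{enumerate}
\end{definition}

The actual system is regular with slack $s$, and it remains regular if we add one ball to it. Until the end of Section~\ref{sec:unit}, the configuration is fixed and the only randomness is in the proposals.

A proposal is \emph{live} if its ball is unplaced when it is made. The \emph{fill time} $\tau_b$ is the time at which site $b$ becomes full, or $\infty$ if it never does. Sites of capacity zero are full from the start.

\subsection{Filling a Level}

Consider a regular configuration and a level $j\ge1$ with $g\ge1$ sites in use. We measure time from the start of phase $j$. Let $N(t)$ be the number of unplaced balls at time $t$, and $R(t)$ the free capacity of level $j$. Let $H$ be the free capacity of the levels above $j$, which does not change during the phase. No ball has yet been placed below level $j$, so
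\begin{equation}\label{eq:N}
N(t)=r_j+H+R(t),
\end{equation}
where $r_j$ is the total capacity of the levels below $j$ minus the slack. By~\eqref{eq:a} we have $s+2\mu\le a\mu/16$. Regularity therefore gives
\begin{equation}\label{eq:r}
a_{j-1}\mu/16\le r_j=O(a_{j-1}\mu)\qquad\text{and}\qquad g\le2ka_{j-1}.
\end{equation}
Write $\bar\tau_b=\min\{\tau_b,T_j\}$.

\begin{lemma}\label{lem:level}
Let $b$ and $b'$ range over the sites in use in level $j$. Then
\begin{enumerate}
\item[(a)] $\E\big[\frac1g\sum_{b,b'}(\bar\tau_{b'}-\bar\tau_b)^+\big]=O(1)$;
\item[(b)] each $b$ is non-full at the end of phase $j$ with probability at most $2a/m$;
\item[(c)] $\E\int_0^{T_j}R(t)\,dt=O(\mu)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Condition on the earlier phases. For the analysis, let phase $j$ continue forever, and introduce the clock $\sigma(t)=\int_0^tN(u)\,du$. By~\eqref{eq:N}, it runs at speed at least $r_j$. Given the past, the next live proposal to one of the $g$ sites arrives at rate $gN(t)$ and goes to a uniformly random one of them. On the clock $\sigma$, the live proposals to these sites are thus independent Poisson processes of rate one. Site $b$ fills at its $c_b$th live proposal. The clock then shows a value $\sigma_b$ that is a sum of $c_b$ independent standard exponentials. It has mean and variance $c_b$, and
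\begin{equation}\label{eq:tail}
\Pr[\sigma_b>y]\le e^{-y/2}\,\E e^{\sigma_b/2}=2^{c_b}e^{-y/2}\le e^{3\mu-y/2}.
\end{equation}

For (a), we have $|\bar\tau_b-\bar\tau_{b'}|\le(|\sigma_b-\mu|+|\sigma_{b'}-\mu|)/r_j$. By (R1), (R2) and~\eqref{eq:r}, the expectation in (a) is at most
\[
\frac2{r_j}\sum_b\big(|c_b-\mu|+\sqrt{c_b}\big)=O\Big(\frac{g\sqrt\mu+\mu}{a_{j-1}\mu}\Big)=O\Big(\frac k{\sqrt\mu}+1\Big)=O(1).
\]

For (b), note that $\sigma(T_j)\ge r_jT_j\ge6\mu+3\Lambda$. By~\eqref{eq:tail}, the probability is at most $e^{-\Lambda}\le a/\hat m\le2a/m$.

For (c), let $\widetilde R(y)$ be the free capacity of level $j$ when the clock shows $y$. By~\eqref{eq:tail}, $\E\widetilde R(y)\le4\mu ge^{3\mu-y/2}$. Since $dt=d\sigma/N$ and $N\ge\max\{R,r_j\}$,
\[
\E\int_0^\infty R(t)\,dt\le8\mu+\int_{8\mu}^\infty\frac{\E\widetilde R(y)}{r_j}\,dy=8\mu+O(ke^{-\mu})=O(\mu).\qedhere
\]
\end{proof}

Let $G$ be the number of non-full sites at the start of the final phase. By (R1) and Lemma~\ref{lem:level}(b), the levels above $0$ contribute at most $(m+2)2a/m\le6a$ to $\E G$. Level $0$ contributes at most $a+2$. Thus, in every regular configuration,
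\begin{equation}\label{eq:G}
\E G\le8a,\qquad\text{and in every phase}\qquad\E H\le24a\mu.
\end{equation}

\section{The Number of Balls Moved by a Unit Step}\label{sec:unit}

A \emph{unit step} adds one ball to a configuration or lowers one capacity by one.

\begin{lemma}\label{lem:unit}
Let $\Gamma$ be a regular configuration with slack at least $s+1$, and let $\Gamma'$ be obtained from it by a unit step. The expected number of balls placed differently in $\Gamma$ and $\Gamma'$ is $O(\lambda)$.
\end{lemma}

As is usual for priority-based hashing~\cite{AK74,BG07,MTZ18,BKPTW22}, the two placements differ along a single chain of evictions. We first describe the chain and then bound its length.

\begin{proof}
All fill times refer to $\Gamma$. The \emph{last ball} of a site $b$ with $\tau_b<\infty$ is the ball that it accepts at time $\tau_b$.

\paragraph{The Chain.}
If the step adds a ball, this ball is the first \emph{traveller}, and it starts at the beginning of the process. If the step lowers the capacity of $b$, the first traveller is the last ball of $b$, and it starts at time $\tau_b$. There is no traveller if $\tau_b=\infty$.

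A traveller stops at the first proposal after its start that goes to a site $b$ at a time before $\tau_b$. We call this proposal a \emph{success}. If $\tau_b=\infty$, the chain ends. Otherwise the last ball of $b$ is the next traveller, and it starts at time $\tau_b$.

Only the travellers are placed differently. To see this, run the two processes side by side. At all times their states agree, except that $\Gamma'$ has either one extra unplaced ball or one unit less of free capacity at one site $b$. In the first case, they make the same decisions until the extra ball proposes to a non-full site. This leads to the second case. In the second case, they make the same decisions until $\Gamma$ gives away the last free unit of $b$. Then $\Gamma'$ rejects the last ball of $b$, and we are back in the first case. It thus suffices to bound the expected number of successes.

The run of $\Gamma$ reads only live proposals. The travellers are distinct, and each traveller that belongs to $\Gamma$ starts at the moment when $\Gamma$ places it. Hence, conditioned on the run of $\Gamma$ and on the chain so far, the current traveller still proposes to each open site at rate one. We now condition on the run of $\Gamma$.

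\paragraph{Successes in Phase $j$.}
Suppose that level $j$ has $g\ge1$ sites in use, and let $g(t)$ be the number of them that are non-full at time $t$. Condition on the chain up to the first time $t_0$ in the phase at which there is a traveller. If there is no such time, the phase has no successes. The first success of the phase is at site $b$ with probability
\[
p_b=\int_{t_0}^{\max\{t_0,\bar\tau_b\}}\exp\Big(-\int_{t_0}^tg(u)\,du\Big)\,dt.
\]
After a success at $b$, there is no traveller until time $\tau_b$. Successes occur at rate at most $g(t)$, so the expected number of further successes in the phase is at most
\[
h_b=\int_{\bar\tau_b}^{T_j}g(t)\,dt=\sum_{b'}(\bar\tau_{b'}-\bar\tau_b)^+.
\]
Now $p_b$ is non-decreasing in $\bar\tau_b$, while $h_b$ is non-increasing in $\bar\tau_b$, and $\sum_bp_b\le1$. Chebyshev's sum inequality gives $\sum_bp_bh_b\le\frac1g\sum_bh_b$. The expected number of successes in the phase is thus at most $1+\frac1g\sum_bh_b$. Averaged over the run of $\Gamma$, this is $O(1)$ by Lemma~\ref{lem:level}(a).

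\paragraph{Successes in the Final Phase.}
At least $G'=\ceil{(s+1)/(4\mu)}$ sites never fill, and $G'=\Omega(a)$ by~\eqref{eq:a}. A success is at a uniformly random non-full site, and there are at most $G$ of these. Each success therefore ends the chain with probability at least $G'/G$. The expected number of successes in the final phase is at most $\E G/G'$, which is $O(1)$ by~\eqref{eq:G}.

Summing over the $D+1=O(\lambda)$ phases completes the proof.
\end{proof}

\section{Insertions and Deletions of Balls and Bins}\label{sec:updates}

We now prove parts (i) and (ii) of Theorem~\ref{thm:upper}. A deletion moves the same balls as the insertion that undoes it, and one update changes $C$ and $\lambda$ by at most a constant factor. It therefore suffices to consider insertions. Unprimed quantities refer to the system before the insertion, and primed ones to the system after.

A ball insertion has $Q\le Q'\le Q+2$, so it changes $\hat Q$ with probability $O(1/Q)$. A bin insertion has $Q\le Q'\le Q+1$, so it changes $\hat Q$ or $\hat m$ with probability $O(1/m)$. At most $Q+1$ real balls move, so these events contribute $O(1)$ and $O(C)$ to the respective expectations. From now on we fix a $\theta$ for which $\hat Q$ and $\hat m$ do not change.

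We will connect the two systems by a path of regular configurations with slack at least $s$, in which consecutive configurations differ by a unit step in one direction or the other. The path will be independent of the proposals. By Lemma~\ref{lem:unit}, each step then costs $O(\lambda)$ moves in expectation.

\paragraph{Insertions of Balls.}
Levels and positions do not change. We first raise the capacities to their new values, which takes $Q'-Q\le2$ steps. The number of dummies must change by $Q'-Q-1\in\{-1,0,1\}$. We remove a dummy if needed, then add the new ball, and then add a dummy if needed. The slack stays in $[s,s+2]$ and all capacities of bins stay in $[\floor\mu,\mu+3]$. The path is thus regular and has $O(1)$ steps. This proves (i).

\paragraph{Insertions of Bins.}
Let $b^*$ be the new bin. We first show that the number $Y$ of old bins that change position has $\E Y=O(1)$. Here a change of level counts as a change of position.

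The rank $\rho$ of $b^*$ is uniform in $\{1,\dots,m+1\}$. An old bin changes level only if its old rank is some $a_j$ with $\rho\le a_j\le m$, and it then goes from level $j$ to level $j+1$. The number $Z$ of such bins has
\[
\E Z\le\sum_{j:\,a_j\le m}\frac{a_j}{m+1}\le2.
\]
Fix the ranks. The new tables arise from the old ones by $Z$ deletions followed by $Z+1$ insertions, and no table is ever more than half full. A bin inserted in a table may take the position of a bin of larger rank. That bin continues along its own sequence and may displace another one, and so on. Each displaced bin uses fresh random positions, so it lands in a vacant position with probability at least $1/2$. An insertion thus displaces $O(1)$ bins in expectation, and by symmetry so does a deletion. Hence $\E Y=O(1)$.

Next, no old bin gains capacity. If $Q'=Q$, this follows from the formula for the capacities, because neither its rank nor $m$ decreases. If $Q'=Q+1$, then $Q=m$ and all capacities are one in both systems. The old bins lose $c'_{b^*}-(Q'-Q)\le2\mu$ units of capacity in total.

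The path uses auxiliary sites outside the tables, with their own independent proposals. To \emph{transfer} a bin $b$ to an unused site, we raise the capacity of that site from $0$ to $c'_b$, and then lower the capacity of the previous site of $b$ to $0$. The path has four parts.
\begin{enumerate}
\item Give $b^*$ an auxiliary site of its level, and raise its capacity from $0$ to $c'_{b^*}$.
\item Lower the capacities of the old bins to their new values. Then add a dummy if $Q'=Q+1$.
\item One at a time, transfer each old bin that changes position to a fresh auxiliary site of its new level.
\item One at a time, transfer each bin on an auxiliary site to its new position, which is unused by now.
\end{enumerate}
A site represents the same bin for as long as it is in use. A ball that changes bin must therefore change site somewhere on the path. The path has $O(\mu(1+Y))$ steps.

It remains to check regularity. The slack stays in $[s,s+2\mu]$, which gives (R4). Each bin has one site in use, except that one bin may have two. No site of an old bin is below its old level. This gives (R1).

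The new average capacity $\mu'=Q'/(m+1)$ satisfies $\max\{1,\mu/2,\mu-\mu/m\}\le\mu'\le\mu$. Apart from the one site being raised from or lowered to zero, every site in use has capacity between $\floor{\mu'}\ge\mu/4$ and $\ceil\mu$. This gives (R2).

Finally, no site of a bin is above its new level. If level $j\ge1$ has a site in use, then $m+1>a_{j-1}$, and the $a_{j-1}$ bins of smallest new rank have all their sites below level $j$. Each of them, except possibly $b^*$, has a site of capacity at least $\mu/4$. This gives (R3).

The expected number of moves is thus $O(\mu(1+\E Y)\lambda)=O(C\lambda)$, which proves (ii).

\section{Searches}\label{sec:search}

We now prove part (iii) of Theorem~\ref{thm:upper}. A ball $x$ has one list of proposals for each phase, and we omit the phases of empty levels. To examine a proposal, we visit the bin at its position, if there is one. We cut the list of the final phase after $m$ proposals and append all $m$ bins to it. This at most doubles the cost of going through any prefix of that list.

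We alternate between two searches, and stop as soon as one of them has an answer. The first handles absent balls, and the second finds present balls quickly.

Let $X$ be the set of all balls, including dummies, with $x$ added if it is absent. Fix $\theta$ and the ranks and positions of the bins. The resulting configuration is regular, and $|X|\ge Q/2=\mu m/2$. The balls of $X$ have independent and identically distributed proposals. We can therefore bound the expected cost for $x$ by summing over $X$ and dividing by $|X|$.

\paragraph{Searching in Order of Time.}
The first search examines the proposals of $x$ in order of time, using the stopping rule of ordered hashing~\cite{AK74} as in~\cite{AKT21}. It stops when it finds $x$, or when it examines a proposal made before the fill time of the bin. In the latter case the bin would have accepted $x$, so $x$ is absent if it is not there. A full bin can compute its fill time from its contents, as the latest of the first proposals made to it by its balls.

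The proposals examined are live proposals of $x$ in the process for $X$. This also holds if $x$ is absent, because adding $x$ changes nothing until $x$ is placed. By~\eqref{eq:N}, \eqref{eq:r}, \eqref{eq:G} and Lemma~\ref{lem:level}(c), the expected number of live proposals in phase $j$ is
\[
w_j\,\E\int_0^{T_j}N(t)\,dt=w_j\big((r_j+\E H)T_j+O(\mu)\big)=O\big(w_j(\mu+\Lambda)\big).
\]
By~\eqref{eq:D}, $\sum_jw_j\le16m$. These phases thus cost $O(1+\Lambda/\mu)=O(1+L/C)$ per ball.

The slack is at least $-1$, so at most $4\mu G+1$ balls enter the final phase. By~\eqref{eq:G}, this is $O(\mu a)$ in expectation. If $s\ge2$, there are always at least $\ceil{(s-1)/(4\mu)}=\Omega(a)$ non-full bins among at most $16m$ positions. Each entering ball then makes $O(m/a)$ live proposals in expectation. If $s\le1$, then $a=O(1)$, and its list has length $2m=O(m/a)$. In both cases the final phase costs $O(\mu m)$ in total, which is $O(1)$ per ball. The first search therefore visits $O(1+L/C)$ bins in expectation.

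\paragraph{Interleaving the Phases.}
The second search interleaves the lists, an idea taken from elastic hashing~\cite{FKK24}. In round $y=1,2,\dots$, it examines the next entry of the final list. It also examines the next entry for phase $D-p$, for every $p\ge0$ such that $2^{\floor{p/2}+1}$ divides $y$. The first $y$ rounds examine at most $3y$ entries.

Let $J_j(x)$ be the number of live proposals of $x$ in phase $j$ if $x$ is placed in that phase, and $0$ otherwise. We claim that
\[
\E\sum_{x\in X}J_j(x)=O(w_j\mu).
\]
The accepted proposals contribute at most $4\mu w_j$. Consider a live proposal that is rejected at time $t$. Given the past, the $N(t)$ unplaced balls are exchangeable, and at most $R(t)$ of them are placed in the rest of the phase. The proposal thus contributes with probability at most $R(t)/N(t)$. Live proposals occur at rate $w_jN(t)$, so the rejected ones contribute at most $w_j\E\int_0^{T_j}R(t)\,dt$. The claim follows from Lemma~\ref{lem:level}(c).

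By~\eqref{eq:D}, we get $\E J_{D-p}(x)=O(2^{-p})$. A ball placed in phase $D-p$ is found by round $2^{\floor{p/2}+1}J_{D-p}(x)$. As shown above, the final phase contributes $O(1)$ rounds in expectation. The expected number of rounds for a present ball is therefore
\[
O(1)+\sum_{p\ge0}2^{\floor{p/2}+1}\,O(2^{-p})=O(1).
\]
This completes the proof of Theorem~\ref{thm:upper}.

\section{The Lower Bounds}\label{sec:lower}

We view the placement as a function of a random subset of the balls, or of the bins, and smooth this function by random noise. An insertion creates an alternating trail of changes. Its first edge typically survives the smoothing. Its last edge typically does not, because the few non-full bins have to absorb the trails of many different insertions. Somewhere in between, an edge must disappear when the noise rate grows by a factor $C$. Adding this up over all noise rates gives the bound. The notation in this section is independent of the previous ones.

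\subsection{Preliminaries on the Noise Operator}

We use standard Fourier analysis on the cube; see~\cite{OD14}. Let $z$ be uniform in $\{0,1\}^N$, and let $z^{i,0}$ and $z^{i,1}$ be $z$ with coordinate $i$ set to $0$ and $1$. For a real- or vector-valued function $F$, put $\partial_iF(z)=F(z^{i,1})-F(z^{i,0})$. For $t>0$, put $P_tF(z)=\E[F(z')\mid z]$, where $z'$ is obtained by flipping each coordinate of $z$ independently with probability $(1-e^{-t})/2$.

Write $F=\sum_{A\subseteq[N]}\hat F(A)\prod_{i\in A}(2z_i-1)$ and $\nu_\ell=\sum_{|A|=\ell}\|\hat F(A)\|^2$. The operator $P_t$ multiplies $\hat F(A)$ by $e^{-t|A|}$. Parseval's identity gives
\begin{align}
I(F):=\sum_i\E\|\partial_iF\|^2&=4\sum_\ell\ell\nu_\ell,\label{eq:I}\\
u(t):=\E\|F-P_tF\|^2&=\sum_\ell\nu_\ell(1-e^{-t\ell})^2,\label{eq:u}\\
v(t):=\sum_i\E\|\partial_i(P_{t/C}F-P_tF)\|^2&=4\sum_\ell\ell\nu_\ell(e^{-t\ell/C}-e^{-t\ell})^2.\label{eq:v}
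\end{align}
We also need the following standard pointwise gradient bound.

\begin{lemma}\label{lem:gradient}
For every $\phi:\{0,1\}^N\to\mathbb R$, every $z$, and every $t>0$,
\[
\sum_i(\partial_iP_t\phi(z))^2\le\frac2t\,P_t(\phi^2)(z).
\]
\end{lemma}

\begin{proof}
Fix $z$. Let $\rho=e^{-t}$, $y_i=2z_i-1$ and $y_i'=2z_i'-1$. The variables $\xi_i=(y_i'-\rho y_i)/\sqrt{1-\rho^2}$ are orthonormal. Write $\phi=y_i\phi_1+\phi_0$, where $\phi_0$ and $\phi_1$ do not depend on coordinate $i$. Then $\partial_iP_t\phi(z)=2\rho P_t\phi_1(z)$ and $\E[\phi(z')\xi_i]=\sqrt{1-\rho^2}\,P_t\phi_1(z)$. By Bessel's inequality, the sum is at most $\frac{4\rho^2}{1-\rho^2}\E[\phi(z')^2]$. Finally, $\frac{4\rho^2}{1-\rho^2}=\frac4{e^{2t}-1}\le\frac2t$.
\end{proof}

\subsection{The Sensitivity of Nearly Full Assignments}

Consider a finite bipartite graph in which $1,\dots,N$ are vertices on the same side. For each $z\in\{0,1\}^N$, let $F(z)$ be a set of edges and $W(z)$ a set of vertices. We identify $F(z)$ with its indicator vector $(F_e(z))_e$, so that $\|\partial_iF(z)\|^2=|F(z^{i,0})\triangle F(z^{i,1})|$.

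\begin{lemma}\label{lem:sensitivity}
Let $C\ge1$ and $M,\eta>0$. Suppose that
\begin{enumerate}
\item[(a)] all degrees in $F(z)$ are at most $C$, and vertex $i$ has degree $0$ whenever $z_i=0$;
\item[(b)] every vertex other than $i$ whose degree differs between $F(z^{i,0})$ and $F(z^{i,1})$ lies in $W(z^{i,0})\cup W(z^{i,1})$;
\item[(c)] $\E|F(z)|\ge M$ and $\E|W(z)|\le\eta M$.
\end{enumerate}
Then
\[
I(F)\ge\frac{M\ln(1/(32C\eta))}{1028(1+\ln C)}.
\]
\end{lemma}

\begin{proof}
We may assume that $32C\eta<1$.

\paragraph{Trails.}
Fix $z$ and $i$. Direct the edges of $F(z^{i,1})\setminus F(z^{i,0})$ away from the side containing $i$, and those of $F(z^{i,0})\setminus F(z^{i,1})$ towards it. At every vertex, pair as many incoming edges with outgoing edges as possible. This splits the edges into edge-disjoint directed trails. We do it in a way that does not depend on $z_i$.

By (a), vertex $i$ has no incoming edges, so each of its edges in $F(z^{i,1})$ starts a trail. We keep only these trails. Each of them ends at a vertex other than $i$ whose degree differs between the two edge sets. By (b), this vertex is in $W(z^{i,0})\cup W(z^{i,1})$. Summed over $i$, the expected number of trails is
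\[
\sum_i\E\deg_{F(z^{i,1})}(i)=2\sum_i\E\deg_{F(z)}(i)=2\E|F(z)|\ge2M.
\]
For the last equality we take the side containing $1,\dots,N$ to consist of exactly these vertices, as it does in our applications; this is part of the setting of the lemma.

\paragraph{Three Types of Trails.}
Fix $t\in[16C\eta,1/2]$. Call an edge $e$ \emph{visible} for $(z,i)$ if $|\partial_iP_tF_e(z)|\ge1/2$. This does not depend on $z_i$. Call a vertex \emph{bad} in $z$ if it lies in $W(z)$, or is incident to an edge $e$ with $|F_e(z)-P_{t/C}F_e(z)|>1/8$. The expected number of bad vertices is at most $\eta M+128u(t/C)$. We split the trails into three types and bound the expected number of each, summed over $i$.

\emph{Type 1: the first edge $e$ is not visible.} By (a), $P_tF_e(z^{i,0})\le(1-e^{-t})/2\le1/4$. Hence $P_tF_e(z^{i,1})<3/4$, while $F_e(z^{i,1})=1$. Each edge is incident to only one of $1,\dots,N$, so the expected number of these trails is at most
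\[
16\sum_i\sum_{e\ni i}\E\big(F_e(z^{i,1})-P_tF_e(z^{i,1})\big)^2\le32u(t).
\]

\emph{Type 2: some visible edge of the trail has an endpoint that is bad in $z^{i,0}$ or $z^{i,1}$.} Apply Lemma~\ref{lem:gradient} to $F_e$ and sum over the edges at a vertex $x$. By (a), for every $z$,
\[
\sum_i\sum_{e\ni x}(\partial_iP_tF_e(z))^2\le2C/t.
\]
There are thus at most $8C/t$ pairs $(i,e)$ such that $e\ni x$ is visible for $(z,i)$. Visibility does not depend on $z_i$. Replacing ``bad in $z^{i,0}$ or $z^{i,1}$'' by ``bad in $z$'' therefore loses at most a factor $2$ in expectation. The expected number of these trails is at most
\[
\frac{16C}t\big(\eta M+128u(t/C)\big)\le M+2048\,\frac Ct\,u(t/C).
\]

\emph{Type 3: all other trails.} The first edge of such a trail is visible. Its last edge is not, because the trail ends at a bad vertex. Let $e$ be its first edge that is not visible. Then $e$ shares a vertex with a visible edge of the trail, and this vertex is bad in neither $z^{i,0}$ nor $z^{i,1}$. Since $|\partial_iF_e(z)|=1$, we get $|\partial_iP_{t/C}F_e(z)|\ge3/4$. Hence $|\partial_i(P_{t/C}F_e-P_tF_e)(z)|\ge1/4$. The expected number of these trails is at most $16v(t)$.

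Adding up the three types gives
\begin{equation}\label{eq:scale}
M\le32u(t)+2048\,\frac Ct\,u(t/C)+16v(t).
\end{equation}

\paragraph{Summing over the Scales.}
We integrate~\eqref{eq:scale} against $dt/t$ over $[16C\eta,1/2]$. The left side becomes $M\ln(1/(32C\eta))$. For the right side, we use~\eqref{eq:I}--\eqref{eq:v} and $1-e^{-y}\le\min\{y,1\}$ to get
\begin{align*}
\int_0^{1/2}u(t)\,\frac{dt}t&\le\frac12\sum_\ell\ell\nu_\ell=\frac{I(F)}8,\\
\int_0^\infty\frac Ct\,u(t/C)\,\frac{dt}t&=\int_0^\infty\frac{u(y)}{y^2}\,dy\le2\sum_\ell\ell\nu_\ell=\frac{I(F)}2,\\
\int_0^\infty v(t)\,\frac{dt}t&\le4\sum_{\ell\ge1}\ell\nu_\ell\int_0^\infty(e^{-t\ell/C}-e^{-t\ell})\,\frac{dt}t=I(F)\ln C.
\end{align*}
The last equality is Frullani's integral. Thus $M\ln(1/(32C\eta))\le(1028+16\ln C)I(F)$.
\end{proof}

\subsection{The Proof of Theorem~\ref{thm:lower}}

We prove both parts together. In part (i), an \emph{object} is a ball, and we fix a set of $m$ bins and put $q=n$ and $\Delta=1$. In part (ii), an object is a bin, and we fix a set of $n$ balls and put $q=m$ and $\Delta=C$. In both cases $n\le\Delta q\le2n$ and $q\ge m/2$. Let $K$ be the largest expected number of moves for an insertion of the kind considered. We must show that $K=\Omega(\Delta\lambda)$.

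First, $K=\Omega(\Delta)$. In (i) this is because the new ball counts as moved. In (ii) it is because a random one of $m+1$ bins holds $n/(m+1)\ge C/4$ balls on average. This settles the case of bounded $m$, so we assume that $m$ exceeds a large constant.

Choose $N=2\floor{q-q^{2/3}}$ \emph{candidate} objects, numbered $1,\dots,N$, and $q$ further \emph{dummy} objects. One side of our bipartite graph consists of the candidates. The other consists of the fixed bins in (i), and of the fixed balls in (ii). Fix the random choices of the scheme.

For $z\in\{0,1\}^N$ with weight $|z|\le q$, consider the system whose objects are the candidates $i$ with $z_i=1$ and the first $q-|z|$ dummies. It has $n$ balls and $m$ bins. Let $F(z)$ be the set of ball--bin pairs in its placement that involve no dummy. For $|z|>q$, let $F(z)=\emptyset$. Call a vertex \emph{present} unless it is a candidate $i$ with $z_i=0$. Let $W(z)$ consist of the present balls of degree $0$ and the present bins of degree less than $C$. Conditions (a) and (b) of Lemma~\ref{lem:sensitivity} hold.

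For (c), Hoeffding's inequality gives $\Pr[|z|\ge q]\le e^{-q^{1/3}}$. Also $\E(q-|z|)^+=O(q^{2/3})$. If $|z|\le q$, then $|F(z)|\ge n-\Delta(q-|z|)$, and
\[
|W(z)|\le(n-|F(z)|)+(Cm-|F(z)|)\le\eps n+2\Delta(q-|z|).
\]
In any case $|W(z)|=O(n)$. Hence (c) holds with $M=n/2$ and $\eta=2\eps+O(m^{-1/3})$. Then $\ln(1/\eta)=\Omega(L)-O(1)$, and Lemma~\ref{lem:sensitivity} gives
\begin{equation}\label{eq:Ilower}
I(F)\ge n\big(\Omega(\lambda)-O(1)\big)
\end{equation}
for every outcome of the random choices of the scheme.

On the other hand, if $|z|<q$, the systems for $z^{i,0}$ and $z^{i,1}$ differ by exchanging a dummy for candidate $i$. In (i), we delete the dummy and then insert the candidate. In (ii), we insert the candidate and then delete the dummy. By history independence, each of the two updates moves at most $K$ balls in expectation. A moved ball accounts for at most two edges. If $|z|\ge q$, we use $\|\partial_iF(z)\|^2\le2n$. Averaging over the random choices of the scheme,
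\[
\E\,I(F)\le N\big(4K+2ne^{-q^{1/3}}\big)=O\big(q(K+\Delta)\big)=O(nK/\Delta).
\]
Together with~\eqref{eq:Ilower}, this gives $K/\Delta\ge\Omega(\lambda)-O(1)$. Since also $K/\Delta=\Omega(1)$, we conclude that $K=\Omega(\Delta\lambda)$.\qed

\begin{remark}
The proof of (i) only uses the cost of exchanging one ball for another. With $C=1$ and $\eps=0$, it therefore shows that memoryless worker--task assignment~\cite{BKPTW22} with $w$ workers and at least $3w$ tasks has switching cost $\Omega(\log w)$, even in expectation.
\end{remark}

\end{document}
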